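\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Cc}{\mathscr C}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Brownian limits for time-changes of horocycle flows]{Brownian limits for twisted integrals and ergodic sums of time-changes of horocycle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for almost every smooth time-change of the horocycle flow on a compact hyperbolic surface, twisted ergodic integrals converge to complex Brownian motion, simultaneously for all non-zero frequencies and all $\Cc^1$ observables. At frequency zero, by contrast, the limit distributions of Bufetov and Forni are compactly supported. We deduce limit theorems for the time-$\tau$ maps of these flows: their ergodic sums split into a Bufetov--Forni term and an independent Gaussian term. For every time-change, including the horocycle flow itself, we show that the fourth moment of twisted integrals is asymptotically Gaussian. The proof uses Ratner's differential equation to construct small perturbations with prescribed ergodic integrals.
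\end{abstract}

\maketitle

\section{Introduction}

Horocycle flows on compact hyperbolic surfaces and their smooth time-changes are the standard testing ground for the statistical theory of parabolic systems. They have zero entropy and are uniquely ergodic. They are also mixing \cite{Mar}, with polynomial decay of correlations \cite{FU} and countable Lebesgue spectrum \cite{FFK}.

The fluctuations of their ergodic integrals are well understood. After Burger's bounds \cite{Bur}, Flaminio and Forni \cite{FF} found an asymptotic expansion, and Bufetov and Forni \cite{BF} proved spatial limit theorems. Ravotti \cite{Rav} derived both results, with explicit formulas, from an ordinary differential equation that goes back to Ratner \cite{Rat}. In these theorems the normalised integrals are uniformly bounded, so the Central Limit Theorem fails.

These results describe the flow at frequency zero. The other frequencies are described by the \emph{twisted} integrals $\int_0^T e^{i\lambda t} f\circ h_t\diff t$. By Poisson summation, twisted integrals also govern the ergodic sums of the time-$\tau$ maps. For the horocycle flow they were bounded by Venkatesh \cite{Ven}, by Tanis and Vishe \cite{TV}, and by Flaminio, Forni and Tanis \cite{FFT}, with applications to sparse equidistribution. To our knowledge, no limit distribution has been identified at a non-zero frequency, for the horocycle flow or for any of its time-changes. In the closest solved case, that of skew translations and quadratic Weyl sums, the limits are again not Gaussian \cite{GM,CM}.

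We show that the typical behaviour at non-zero frequencies is the same as for a hyperbolic flow. For almost every time-change, twisted integrals converge to \emph{Brownian motion}, and different positive frequencies are asymptotically independent. This yields the discrete time counterpart of Bufetov and Forni's theorem, in which a new Gaussian term appears. The exceptional set of time-changes does not depend on the frequency, on the time step, or on the observable.

Smooth zero entropy systems with Gaussian fluctuations have been constructed in \cite{DDKN,DFK,CS}. These are skew products built for the purpose, whose fibres carry an exponentially mixing action. The flows considered here have polynomial derivative growth in every direction, and the mechanism is different.

The proof has three ingredients. The first is the shearing of nearby orbits, used in the study of mixing since \cite{Mar}. It makes the law of a twisted integral almost invariant under linear and quadratic changes of phase. We combine it with the $L^4$ orthogonality of Fefferman and C\'ordoba and with a comparison of square functions at consecutive scales, in the spirit of the high-low method of \cite{GMW}. This gives the asymptotic fourth moment for \emph{every} time-change. A related $L^4$ bound, for $K$-types in a fixed automorphic representation, is due to Bernstein and Reznikov \cite{BR}. Shearing alone cannot give more: quadratic Weyl sums have the same symmetries and the same fourth moment.

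The second ingredient reverses the method of \cite{Rat,Bur,Rav}. Instead of computing the integrals of a given function, we use the differential equation to construct a function whose integrals along many long orbit segments are prescribed. This function is polynomially small in $T$, and its frequencies are at most a power of $\log T$. Adding it to the time-change gives independent phases to the pieces of a twisted integral, as in the random series of Salem and Zygmund \cite{SZ}. The third ingredient is a sampling argument, similar to the symmetrisation of \cite{VC}, which turns this into a statement about individual time-changes.

We do not prove the Central Limit Theorem for any specified time-change. In particular, for the horocycle flow itself we obtain only the second and fourth moments, and the limit distribution remains unknown.

\subsection{Organisation of the paper}
The results are stated in Section~\ref{sec:statement}. Sections~\ref{sec:second} and~\ref{sec:fourth} treat the second and fourth moments and prove Theorem~\ref{thm:moments}. Section~\ref{sec:ode} contains the key construction, Proposition~\ref{prop:interpolation}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:random}, and Corollary~\ref{cor:orbits} and Theorem~\ref{thm:maps} in Section~\ref{sec:consequences}.

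\section{Statement of the main results}\label{sec:statement}

\subsection{Preliminaries and notation}
Let $\Gamma$ be a cocompact lattice in $G=\PSL(2,\R)$, and let $\vol$ be the Haar probability measure on $M=\Gamma\backslash G$. The matrices
\[
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
X=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad
V=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
define vector fields on $M$. The horocycle flow $h_t(x)=x\exp(tU)$ and the geodesic flow $\phi_t(x)=x\exp(tX)$ satisfy $\phi_t\circ h_s=h_{e^{-t}s}\circ\phi_t$.

The Casimir operator $\square=-X^2+X-UV$ commutes with $U,X,V$, and its eigenvalues form a discrete set. With $\Theta=(U-V)/2$, the operator $\Delta=\square-2\Theta^2$ is a Laplacian on $M$, and $\Delta\ge-\Theta^2$. We denote by $W^r$ the associated Sobolev spaces. We fix a real orthonormal basis $(e_j)_{j\ge1}$ of eigenfunctions of $\Delta$, ordered by eigenvalue.

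Given a positive $\alpha\in\Cc^2(M)$, the \emph{time-change} $h^\alpha_t$ is the flow generated by $U_\alpha=U/\alpha$. It preserves the probability measure $\vol_\alpha=\alpha\vol/\vol(\alpha)$. For $f\in\Cc^1(M,\C)$ we set
\[
I_f(x,\lambda,T)=\int_0^Te^{i\lambda t}f\circ h^\alpha_t(x)\diff t,
\qquad
\sigma_\alpha^2(f,\lambda)=\lim_{T\to\infty}\frac1T\int_M|I_f(x,\lambda,T)|^2\diff\vol_\alpha .
\]
By complex conjugation it is enough to consider $\lambda>0$. The limit exists by Theorem~\ref{thm:moments} below.

A \emph{Gaussian measure of order $p>0$} is the law $\PP$ of a random series
\[
\alpha=\alpha_0+\sum_{j\ge1}\omega_j\zeta_je_j,
\qquad\text{where}\quad
\sum_j\omega_j\norm{e_j}_{\Cc^2}<\infty
\quad\text{and}\quad
\inf_j\,\omega_j\exp(j^p)>0 .
\]
Here $\alpha_0\in\Cc^2(M,\R)$ and the $\zeta_j$ are independent standard Gaussian variables. If $\alpha_0>0$, then $\alpha>0$ with positive probability. For $\alpha_0=1$, the choices $\omega_j=j^{-r}$ with $r$ large, $\omega_j=\exp(-j^p)$, and $\omega_j=e^{-j}$ give measures on finitely differentiable, smooth, and real-analytic functions respectively.

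\subsection{The main result}
A standard complex Brownian motion $\mathcal B$ is normalised by $\E|\mathcal B(1)|^2=1$.

\begin{theorem}\label{thm:main}
Let $\PP$ be a Gaussian measure of order $p\le10^{-4}$. For $\PP$-almost every positive $\alpha$ the following holds. Let $\lambda_1,\dots,\lambda_d$ be any distinct positive numbers, let $f_1,\dots,f_d\in\Cc^1(M,\C)$, and let $x$ be distributed according to any absolutely continuous probability measure on $M$. Then, as $T\to\infty$,
\begin{equation}\label{eq:main}
\Big(\phi_{\log T}(x),\ \big(T^{-\frac12}I_{f_l}(x,\lambda_l,sT)\big)_{l\le d,\ s\in[0,1]}\Big)
\longrightarrow
\Big(y,\ \big(\sigma_\alpha(f_l,\lambda_l)\,\mathcal B_l\big)_{l\le d}\Big)
\end{equation}
in distribution in $M\times\Cc([0,1],\C^d)$. Here $y\sim\vol$, the $\mathcal B_l$ are standard complex Brownian motions, and $y,\mathcal B_1,\dots,\mathcal B_d$ are independent.

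For a measure of arbitrary order, the same holds for frequencies in any prescribed countable set.
\end{theorem}

Since $\alpha_0$ is arbitrary, the proof shows that the time-changes for which the first statement fails form a shy subset of $\Cc^r(M)$, in the sense of \cite{HSY}, for each $2\le r\le\infty$. The theorem has the following consequences for individual orbits.

\begin{corollary}\label{cor:orbits}
Let $\alpha$ and the frequencies be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(i)] There is $A>0$, depending only on $M$, such that for \emph{every} $x_0\in M$ the convergence \eqref{eq:main} holds for $x=h_t^\alpha(x_0)$, with $t$ uniformly distributed in $[0,T^A]$.
\item[(ii)] If $\sigma_\alpha(f,\lambda)>0$, then $\limsup_{T\to\infty}T^{-1/2}|I_f(x,\lambda,T)|=\infty$ for almost every $x$.
\end{itemize}
\end{corollary}

\subsection{Limit theorems for the time-$\tau$ maps}
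We recall the Flaminio--Forni expansion in the form of \cite[Theorem 2]{Rav}. Let $F\in W^6$ have zero average. To each eigenvalue $\mu=(1-\nu^2)/4>0$ of $\square$ are attached two continuous functions $\mathcal D^\pm_\mu F$, with $\sum_\mu\norm{\mathcal D_\mu^\pm F}_\infty<\infty$. For $T\ge1$, up to an error $O(1+\log T)$, the integral $\int_0^TF\circ h_t(x)\diff t$ equals the value at $\phi_{\log T}(x)$ of
\[
\sum_{0<\mu<1/4}\Big(T^{\frac{1-\nu}2}\mathcal D_\mu^+F+T^{\frac{1+\nu}2}\mathcal D_\mu^-F\Big)
+T^{\frac12}\log T\;\mathcal D^-_{1/4}F+T^{\frac12}\,\mathfrak D_TF,
\]
where the middle term is present only if $1/4$ is an eigenvalue, and
\[
\mathfrak D_TF=\sum_{\mu\ge1/4}\Big(\cos\big(\tfrac{\Im\nu}2\log T\big)\,\mathcal D^+_\mu F+\sin\big(\tfrac{\Im\nu}2\log T\big)\,\mathcal D^-_\mu F\Big).
\]

\begin{theorem}\label{thm:maps}
Let $\tau>0$, and let $\alpha$ satisfy the conclusion of Theorem~\ref{thm:main} for the frequencies $2\pi m/\tau$, $m\ge1$. Let $f\in\Cc^3(M,\R)$ and $x\sim\vol_\alpha$. Then
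\[
\varsigma^2=\frac2\tau\sum_{m\ge1}\sigma^2_\alpha(f,2\pi m/\tau)
\]
is finite, and the following holds as $N\to\infty$.
\begin{itemize}
\item[(i)] The process
\[
N^{-\frac12}\Big(\sum_{0\le n<sN}f\circ h^\alpha_{n\tau}(x)-\frac1\tau\int_0^{sN\tau}f\circ h_t^\alpha(x)\diff t\Big),\qquad s\in[0,1],
\]
converges in distribution to a real Brownian motion of variance $\varsigma^2$. It is asymptotically independent of $\phi_{\log N}(x)$.
\item[(ii)] Assume that $F=\alpha f\in W^6$ has zero average and that $\mathcal D_\mu^-F\equiv0$ for $0<\mu\le1/4$. Let $T=N\tau/\vol(\alpha)$. Then the L\'evy--Prokhorov distance between the distributions of
\[
N^{-\frac12}\sum_{n=0}^{N-1}f\circ h^\alpha_{n\tau}(x)
\qquad\text{and}\qquad
\frac{\mathfrak D_TF(y)}{\sqrt{\tau\vol(\alpha)}}+\varsigma\,\mathcal N
\]
tends to zero, where $y\sim\vol$ and $\mathcal N$ is an independent standard Gaussian variable.
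\end{itemize}
\end{theorem}

If $\mathcal D^-_\mu F\not\equiv0$ for some $\mu\le1/4$, the integral has larger order than $\sqrt N$, and by (i) it determines the limit law of the sums. At the other extreme, if $f=U_\alpha u$ is a smooth coboundary for the flow, then (i) is the classical invariance principle for the ergodic sums of $f$ under $h^\alpha_\tau$. In this case $\sigma_\alpha(f,\lambda)=\lambda\sigma_\alpha(u,\lambda)$, by integration by parts.

\subsection{Moments for every time-change}
The next result involves no randomness, and it applies to the horocycle flow itself. Its last assertion shows that the limits above are non-degenerate outside a subspace of observables of infinite codimension.

\begin{theorem}\label{thm:moments}
For every positive $\alpha\in\Cc^2(M)$, every $\lambda>0$ and every $f\in\Cc^1(M,\C)$, the limit $\sigma^2_\alpha(f,\lambda)$ exists, and
\[
\lim_{T\to\infty}\frac1{T^2}\int_M|I_f(x,\lambda,T)|^4\diff\vol_\alpha=2\,\sigma_\alpha^4(f,\lambda).
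\]
The Hermitian form $\sigma_\alpha^2(\cdot,\lambda)$ is continuous on $\Cc^1(M,\C)$ and has infinite rank.
\end{theorem}

\section{Shearing and the second moment}\label{sec:second}

By the expansion recalled above and mollification, there is $\kappa\in(0,1/4]$ such that, for all Lipschitz functions $F$, all $x\in M$ and all $t>0$,
\begin{equation}\label{eq:equi}
\Big|\int_0^tF\circ h_s(x)\diff s-t\vol(F)\Big|\le C\norm F_{\mathrm{Lip}}\,t^{1-\kappa}.
\end{equation}
We also require $\kappa<\frac12(1-\Re\sqrt{1-4\mu_1})$, where $\mu_1$ is the smallest positive eigenvalue of $\square$. We set $\delta=\kappa/26$.

We work in the time of the horocycle flow. For $a\in\Cc^2(M,\R)$, $f\in\Cc^1(M,\C)$ and an interval $I$, let
\[
A(x,t)=\int_0^ta\circ h_s(x)\diff s,\qquad
S(I)(x)=S^a_f(I)(x)=\int_Ie^{iA(x,t)}f\circ h_t(x)\diff t .
\]
We will take $a=\lambda\alpha$. Note the cocycle relation
\begin{equation}\label{eq:cocycle}
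S(t+I)=e^{iA(\cdot,t)}\,S(I)\circ h_t .
\end{equation}
In this section and the next we fix $R\ge1$ and assume that $a$ is \emph{admissible}, that is,
\[
\bar a:=\vol(a)\ge1/R\qquad\text{and}\qquad\norm a_{\Cc^2}\le R\bar a .
\]
Constants depend only on $M$ and $R$. We write $\norm f_X=\norm f_\infty+\norm{Xf}_\infty$ and, for $q\in\{2,4\}$,
\[
N_q(T)=\sup_{0<|I|\le T}|I|^{-\frac12}\norm{S(I)}_q\le T^{\frac12}\norm f_\infty ,
\]
where $\norm\cdot_q$ is the norm of $L^q(\vol)$. Our aim is to bound $N_q$ independently of $T$.

\subsection{Quadratic phases}
We begin with a form of Young's inequality for Stieltjes integrals.

\begin{lemma}\label{lem:young}
Let $I\subset[0,T]$. Let $m(x,t)$ be measurable, with $|m|\le H$ and $|m(x,t)-m(x,t')|\le H|(t-t')/T|^{3/4}$. Then
\[
\Big\lVert\int_Im(\cdot,t)\,e^{iA(\cdot,t)}f\circ h_t\diff t\Big\rVert_q\le CHN_q(T)\,T^{\frac12}.
\]
\end{lemma}

\begin{proof}
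Divide $I$ into $2^n$ equal intervals, and let $m_n$ be $m$ frozen at their left endpoints. The integral with multiplier $m_{n+1}-m_n$ is a sum of $2^n$ terms. Each is bounded pointwise by $H2^{-3n/4}|S(J)|$ for an interval $J$ of length at most $2^{-n}T$. Its norm is therefore at most $2^{-n/4}HN_q(T)T^{1/2}$, and we sum over $n$.
\end{proof}

For $I\subset[0,T]$ and $(b,c)\in\R^2$, let $S^{b,c}(I)$ be the integral $S(I)$ with the additional factor $e^{i(bt/T+ct^2/T^2)}$. Let $B=1+|b|+|c|$. By Lemma~\ref{lem:young},
\begin{equation}\label{eq:Sbc}
\norm{S^{b,c}(I)}_q\le CBN_q(T)\,T^{\frac12}.
\end{equation}

\begin{lemma}\label{lem:shear}
For all $T\ge1$ and $(b,c)\in\R^2$ there is $g\in G$ such that, for all $I\subset[0,T]$,
\[
\norm{S(I)(\,\cdot\,g)-S^{b,c}(I)}_q\le CB^3\big(N_q(T)+\norm f_{\Cc^1}\big)T^{\frac12-\kappa}.
\]
If $c=0$, then $g=\exp(r'X)$ with $|r'|\le CB/T$, and $\norm f_{\Cc^1}$ can be replaced by $\norm f_X$.
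\end{lemma}

\begin{proof}
If $T$ is bounded or $B>T^{1/4}$, the identity element works by \eqref{eq:Sbc}. Otherwise define $r$ and $v$ by $e^{2r}=1+b/(\bar aT)$ and $e^{3r}v=-c/(\bar aT^2)$, and set
\[
g=\begin{pmatrix}e^{-r}&0\\-v&e^r\end{pmatrix},\qquad
d_t=e^{-r}+vt,\qquad
\vartheta(t)=\frac{e^rt}{d_t},\qquad
\ell_t=\begin{pmatrix}d_t&0\\-v&d_t^{-1}\end{pmatrix}.
\]
Multiplying matrices gives $h_{\vartheta(t)}(xg)=h_t(x)\ell_t$. On $[0,T]$ we have $\vartheta'(t)=d_t^{-2}$, so that
\begin{equation}\label{eq:theta}
\bar a\,(\vartheta'(t)-1)=b/T+2ct/T^2+O(B^2/T^2).
\end{equation}
Moreover, $\ell_t-\mathrm{Id}$ and $\vartheta'(t)-1$ are $O(B/(\bar aT))$, and their derivatives in $t$ are $O(B/(\bar aT^2))$.

Let $F_s(z)=a(z\ell_s)\vartheta'(s)-a(z)$. A change of variable gives
\[
A(xg,\vartheta(t))-A(x,t)=\int_0^tF_s\circ h_s(x)\diff s .
\]
The average of $F_s$ is $\bar a(\vartheta'(s)-1)$. By admissibility, $\norm{F_s}_{\Cc^1}\le CB/T$ and $\norm{\partial_sF_s}_{\Cc^1}\le CB/T^2$. On an interval $[t,t']$ we write $F_s=F_t+\int_t^s\partial_uF_u\diff u$ and apply \eqref{eq:equi} and \eqref{eq:theta}. We find that
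\[
E(x,t)=A(xg,\vartheta(t))-A(x,t)-bt/T-ct^2/T^2
\]
satisfies $E(x,0)=0$ and $|E(x,t)-E(x,t')|\le CB^2T^{-\kappa}|(t-t')/T|^{1-\kappa}$.

We have $|\vartheta(t)-t|\le CB$ and $f(z\ell_t)\vartheta'(t)=f(z)+O(B\norm f_{\Cc^1}/T)$. The same change of variable therefore gives
\[
S(I)(xg)=\int_Ie^{iE(x,t)}e^{i(bt/T+ct^2/T^2)}e^{iA(x,t)}f\circ h_t(x)\diff t+O(B\norm f_{\Cc^1}).
\]
It remains to apply Lemma~\ref{lem:young} to $m=(e^{iE}-1)e^{i(bt/T+ct^2/T^2)}$, with $H=CB^3T^{-\kappa}$. If $c=0$, then $g$ and $\ell_t$ are diagonal, so only the derivative $Xf$ is used.
\end{proof}

\subsection{Almost orthogonality}
We write $I\perp J$ if the intervals $I$ and $J$ have disjoint interiors.

\begin{lemma}\label{lem:orth}
Let $T\ge1$, let $I_1,\dots,I_4\subset[0,T]$ be intervals, and let $S_j=S(I_j)$.
\begin{itemize}
\item[(i)] If $I_1\perp I_2$ and $W\in\Cc^1(M)$, then
\[
\Big|\int_MW\,S_1\overline{S_2}\diff\vol\Big|\le C\norm W_X\big(N_2(T)+\norm f_X\big)^2\,T^{1-\delta}.
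\]
\item[(ii)] Assume that $I_1\perp I_2$ or $I_3\perp I_4$, and also that $I_1\perp I_4$ or $I_3\perp I_2$. Then
\[
\Big|\int_MS_1\overline{S_2}S_3\overline{S_4}\diff\vol\Big|\le C\big(N_4(T)+\norm f_{\Cc^1}\big)^4\,T^{2-\delta}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We prove (ii). Let $N=N_4(T)+\norm f_{\Cc^1}$ and $\eta=T^{-\kappa/13}$. Remove a piece of length $\eta T$ from both ends of each interval, possibly leaving it empty. This changes the integral by at most $C\eta^{1/2}N^4T^2$.

For points $Ts_j$ in the shortened intervals, put
\[
P_1=s_1-s_2+s_3-s_4,\qquad P_2=s_1^2-s_2^2+s_3^2-s_4^2 .
\]
We have the identity $P_2=-2(s_1-s_2)(s_3-s_2)+P_1(2s_4+P_1)$. If $|P_1|\le\eta^2/3$, the hypothesis implies $|s_1-s_2|\ge\eta$ and $|s_3-s_2|\ge\eta$, and hence $|P_2|\ge\eta^2$. Thus $\max(|P_1|,|P_2|)\ge\eta^2/3$ in all cases.

Fix a Schwartz function $\Phi$ on $\R^2$ of integral $1$ whose Fourier transform is supported in $(-\frac13,\frac13)^2$. Write $S_j^{b,c}$ for the modulated integrals over the shortened intervals. At every point of $M$,
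\[
\int_{\R^2}\eta^4\Phi(\eta^2b,\eta^2c)\,S_1^{b,c}\,\overline{S_2^{b,c}}\,S_3^{b,c}\,\overline{S_4^{b,c}}\diff b\diff c=0 .
\]
By Lemma~\ref{lem:shear}, \eqref{eq:Sbc} and the invariance of $\vol$, the integral over $M$ of the product of the four factors differs from its value at $b=c=0$ by at most $CB^6N^4T^{2-\kappa}$. The total bound is $C(\eta^{1/2}+\eta^{-12}T^{-\kappa})N^4T^2$, as required.

The proof of (i) is the same, with $c=0$ and an average over $b$ alone. We use that $|s_1-s_2|\ge2\eta$ and that $|W(xg)-W(x)|\le CB\norm W_X/T$.
\end{proof}

\begin{proposition}\label{prop:second}
We have $N_2(T)\le C\norm f_X$ for all $T$. There is a Hermitian form $\sigma^2(a,\cdot)$ such that, for $T\ge1$,
\begin{equation}\label{eq:variance}
\big|T^{-1}\norm{S([0,T])}_2^2-\sigma^2(a,f)\big|\le C\norm f_X^2\,T^{-\delta}.
\end{equation}
In particular, $\sigma^2(a,f)$ depends continuously on the admissible function $a$.
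\end{proposition}

\begin{proof}
Let $\norm f_X=1$ and $\mathcal V(L)=\norm{S([0,L])}_2^2$. Cut an interval into two halves and apply Lemma~\ref{lem:orth}-(i). Since $N_2(2L)\le\sqrt2N_2(L)$, we get
\[
1+N_2(2^{n+1})^2\le(1+C2^{-\delta n})\big(1+N_2(2^n)^2\big).
\]
Hence $N_2$ is bounded. The same lemma now gives
\[
|\mathcal V(L+L')-\mathcal V(L)-\mathcal V(L')|\le C(L+L')^{1-\delta}\qquad\text{for }L+L'\ge1 .
\]
Therefore $\lim_n2^{-n}\mathcal V(2^nL)$ exists, and for $L\ge1$ it differs from $\mathcal V(L)$ by at most $CL^{1-\delta}$. This limit is additive and non-negative in $L$, hence linear.
\end{proof}

The next lemma shows that a small, slowly varying multiplier has a small effect, even after conditioning on the position of $\phi_{\log T}(x)$.

\begin{lemma}\label{lem:multiplier}
Let $T\ge1$ and let $I\subset[0,T]$ have length at least $T^{1/2}$. Bisect it repeatedly into intervals $J$ of common length $L\in[T^{\kappa/2},2T^{\kappa/2})$. Let $w\ge0$ and $m$ be $\Cc^1$ functions on $M$ such that $\norm w_{\Cc^1}$, $\norm m_X$ and $T^\kappa\norm{Um}_\infty$ are at most $H$. Then, with $W=w\circ\phi_{\log T}$,
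\[
\int_MW\,|S_{fm}(I)|^2\diff\vol\le2\norm m_\infty^2\int_MW\sum_J|S_f(J)|^2\diff\vol+CH^3\norm f_X^2\,T^{1-\kappa\delta/2}.
\]
\end{lemma}

\begin{proof}
For $0\le t\le T$ we have $W\circ h_{-t}=w\circ h_{-t/T}\circ\phi_{\log T}$. The geodesic flow preserves $\norm\cdot_X$, so $\norm{W\circ h_{-t}}_X\le CH$. By \eqref{eq:cocycle}, Lemma~\ref{lem:orth}-(i) and Proposition~\ref{prop:second}, bisecting an interval of length $L'$ produces a cross term of size at most $CH^3\norm f_X^2(L')^{1-\delta}$. Summing over all bisections,
\[
\int_MW|S_{fm}(I)|^2\diff\vol\le\sum_J\int_MW|S_{fm}(J)|^2\diff\vol+CH^3\norm f_X^2\,TL^{-\delta}.
\]
Freezing $m$ along each $J$ gives $|S_{fm}(J)|\le\norm m_\infty|S_f(J)|+H\norm f_\infty T^{-\kappa}L^2$. The last term contributes at most $CH^3\norm f_\infty^2T^{1-2\kappa}L^3\le CH^3\norm f^2_\infty T^{1-\kappa/2}$ in total.
\end{proof}

\section{The fourth moment}\label{sec:fourth}

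\subsection{The quadratic variation}
Let $I_1,\dots,I_{2^n}$ be the partition of $[0,T]$ into equal intervals, and let
\[
Q_n=Q_n(T)=T^{-1}\sum_j|S(I_j)|^2 .
\]

\begin{proposition}\label{prop:fourth}
We have $N_4(T)\le C\norm f_{\Cc^1}$ for all $T$, and $T^{-2}\norm{S([0,T])}_4^4\to2\sigma^4(a,f)$. Moreover, for every $n$,
\begin{equation}\label{eq:QV}
\norm{Q_n(T)-\sigma^2(a,f)}_2\le C2^{-n/2}\norm f^2_{\Cc^1}+o(1)\qquad\text{as }T\to\infty,
\end{equation}
uniformly over admissible $a$ with $\bar a\le R$.
\end{proposition}

\begin{proof}
Let $\norm f_{\Cc^1}=1$ and $N=N_4(T)+1$. Suppose that $L=2^{-n}T\ge1$. If $I_j^\pm$ are the halves of $I_j$, then
\[
Q_n-Q_{n+1}=\frac2T\,\Re\sum_jZ_j,\qquad Z_j=S(I_j^-)\overline{S(I_j^+)} .
\]
Let $D$ be the largest power of $2$ not exceeding $\min(2^n,L^{\delta/3})$, and split the sum into groups of $D$ consecutive terms. We have $\norm{Z_j}_2\le N^2L$. If $j\ne j'$ lie in the same group, then \eqref{eq:cocycle} and Lemma~\ref{lem:orth}-(ii) at scale $DL$ give $|\langle Z_j,Z_{j'}\rangle|\le CN^4(DL)^{2-\delta}$. The sum over one group thus has squared norm at most $CN^4L^2(D+D^4L^{-\delta})\le CN^4L^2D$. Adding the groups,
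\[
\norm{Q_n-Q_{n+1}}_2\le CN^2D^{-\frac12}\le CN^2\big(2^{-n/2}+L^{-\delta/6}\big).
\]
Let $L_0\ge1$ and $T\ge2^nL_0$, and choose $n'\ge n$ with $2^{-n'}T\in[L_0,2L_0)$. Summing two geometric series, we obtain
\begin{equation}\label{eq:telescope}
\norm{Q_n-Q_{n'}}_2\le CN^2\big(2^{-n/2}+L_0^{-\delta/6}\big),\qquad\text{while}\qquad Q_{n'}\le2L_0 .
\end{equation}

Now expand $|\sum_jS(I_j)|^4$. Lemma~\ref{lem:orth}-(ii) applies to every quadruple of indices other than those of the form $(j,j,j',j')$ or $(j,j',j',j)$. Hence
\begin{equation}\label{eq:expand}
T^{-2}\norm{S([0,T])}_4^4=2\norm{Q_n}_2^2+O\big((2^{-n}+2^{4n}T^{-\delta})N^4\big).
\end{equation}
Choose $n$ and $L_0$ large, and then $T_0$ large. By \eqref{eq:telescope} and \eqref{eq:expand}, for $T\ge T_0$ we have $T^{-1/2}\norm{S([0,T])}_4\le C+\frac12N_4(T)$. This is trivial for $T<T_0$. Since $N_4$ is finite and non-decreasing, $N_4(T)\le2C$.

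With $L=2^{-n'}T$, the function $Q_{n'}$ is the average of $2^{n'}$ iterates of $L^{-1}|S([0,L])|^2$ under $h_L$. For fixed $L_0$ and $\bar a\le R$, these functions range over a bounded subset of $\Cc^1(M)$, which is precompact in $L^2$. The horocycle flow is mixing, so $Q_{n'}-\vol(Q_{n'})\to0$ in $L^2$, uniformly in $a$. By \eqref{eq:variance}, $\vol(Q_{n'})=\sigma^2(a,f)+O(L_0^{-\delta})$. Letting $L_0\to\infty$ in \eqref{eq:telescope} proves \eqref{eq:QV}. For a given $a$ we may enlarge $R$ so that $\bar a\le R$, and the limit of the fourth moment then follows from \eqref{eq:expand}.
\end{proof}

Decomposing a subinterval of $I$ into dyadic pieces, we deduce the maximal inequality
\begin{equation}\label{eq:maximal}
\Big\lVert\sup_{J\subset I}|S(J)|\Big\rVert_4\le C\norm f_{\Cc^1}\sum_{n\ge0}\big(2^n(2^{-n}|I|)^2\big)^{\frac14}\le C\norm f_{\Cc^1}|I|^{\frac12}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:moments}}
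Write $\bar\alpha=\vol(\alpha)$, and define $u(x,t)$ by $\int_0^{u(x,t)}\alpha\circ h_s(x)\diff s=t$. Then $h^\alpha_t(x)=h_{u(x,t)}(x)$. By a change of variable and \eqref{eq:equi},
\begin{equation}\label{eq:u}
I_f(x,\lambda,t)=S^{\lambda\alpha}_{\alpha f}([0,u(x,t)])(x),\qquad|u(x,t)-t/\bar\alpha|\le C_\alpha t^{1-\kappa}.
\end{equation}
For $t\le T$, the interval between $u(x,t)$ and $t/\bar\alpha$ lies in one of $O(T^\kappa)$ fixed intervals of length $O(T^{1-\kappa})$. Applying \eqref{eq:maximal} to each of them, we obtain
\begin{equation}\label{eq:transfer}
\Big\lVert\sup_{t\le T}\big|I_f(\cdot,\lambda,t)-S^{\lambda\alpha}_{\alpha f}([0,t/\bar\alpha])\big|\Big\rVert_4\le C\norm f_{\Cc^1}T^{\frac12-\frac\kappa4}.
\end{equation}
The constant depends only on $\alpha$ and on a positive lower bound for $\lambda$.

The modulus of $S([0,T])$ changes by $O(t)$ under composition with $h_t$. In its normalised second and fourth moments with respect to $\vol_\alpha$, we can therefore replace the density $\alpha/\bar\alpha$ by its average over any fixed horocycle time, with error $o(1)$. These averages tend to $1$ uniformly. Propositions~\ref{prop:second} and~\ref{prop:fourth} now give both limits, with
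\[
\sigma_\alpha^2(f,\lambda)=\sigma^2(\lambda\alpha,\alpha f)/\bar\alpha .
\]

It remains to show that $\sigma^2(a,\cdot)$ has infinite rank. Take a small box with coordinates $x_0\exp(vV)\exp(rX)\exp(sU)$. In it $U=\partial_s$ and $Uv=Xv=0$. Choose a smooth $F$, supported in the box, whose twisted integrals across the box are not all zero. Let $F_n=e^{inv}F$, so that $\norm{F_n}_X=\norm F_X$. We have
\[
\frac1L\norm{S_{F_n}([0,L])}_2^2=\int_{-L}^L\Big(1-\frac{|t|}L\Big)\int_Me^{iA(\cdot,t)}\,F_n\circ h_t\;\overline{F_n}\diff\vol\diff t .
\]
When an orbit leaves the box and returns within time $L$, its coordinate $v$ is changed by one of finitely many M\"obius maps, each conjugate to a non-trivial element of $\Gamma$. None is a translation, because $\Gamma$ has no parabolic elements. By the Riemann--Lebesgue Lemma, the returns contribute $o(1)$ as $n\to\infty$.

The remaining contribution does not depend on $n$. As $L\to\infty$, it tends to the integral over a transversal of the squared modulus of the twisted integral across the box, which is positive. Since \eqref{eq:variance} is uniform in $n$, the sequence $\sigma^2(a,F_n)$ has a positive limit. On the other hand, $F_n\to0$ weakly in $L^2$. By \eqref{eq:variance} and polarisation, $F_n$ also tends weakly to zero for the form $\sigma^2(a,\cdot)$. These two facts are incompatible with finite rank. \qed

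\section{Prescribing ergodic integrals by an ODE}\label{sec:ode}

Let $k$ be a large integer and $\rho=k^{-1000}$. We call $z_1,\dots,z_k\in M$ \emph{separated} if the arcs $\{h_s(z_i):-1\le s\le2\}$ are at mutual distance at least $k^{-2}$. Let
\[
\mathcal T_i=\big\{h_s\big(z_i\exp(rX)\exp(vV)\big):\ -1<s<2,\ |r|,|v|<\rho\big\}.
\]
Since $M$ is compact and there are no closed horocycles, tubes of sufficiently small radius around such arcs are embedded, uniformly in the base point.

\begin{proposition}\label{prop:interpolation}
For every $H$ there are $C$ and $k_0$ with the following property. Let $k\ge k_0$ and $T\ge1$, let $z_1,\dots,z_k$ be separated, and let $\theta_1,\dots,\theta_k\in\Cc^\infty_c((0,1),\R)$ satisfy $\norm{\theta_i}_{\Cc^8}\le H$. Then there exist a real function
\[
\gamma\in\operatorname{span}\{e_j:j\le k^{1000}\},\qquad\norm\gamma_\infty\le k^{1000}\,T^{-\kappa},
\]
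and smooth real functions $E_i$ on $\mathcal T_i$ such that
\[
UE_i=T\,\gamma\circ\phi_{-\log T},\qquad|E_i-\theta_i(s)|\le C/k,\qquad|XE_i|\le k^{1000}.
\]
\end{proposition}

In particular, the integral of $\gamma$ along the orbit of $\phi_{-\log T}(z_i)$ up to time $sT$ is $\theta_i(s)+O(1/k)$. We first solve the problem for $T=1$, with a function that oscillates rapidly in the geodesic direction. We then transport this solution to scale $T$.

\subsection{Anisotropic norms}
In the coordinates $z\exp(sU)\exp(rX)\exp(vV)$ around any point $z$, a computation with the adjoint representation gives
\begin{equation}\label{eq:coords}
V=\partial_v,\quad X=\partial_r+v\partial_v,\quad U=e^r\partial_s-2v\partial_r-v^2\partial_v,\quad\square=-\partial_r^2+\partial_r-e^r\partial_s\partial_v .
\end{equation}
Let $\Omega=k^{32}$. Let $|F|_m$ be the sum of the $L^2$ norms of all derivatives of $F$ of order at most $m$ along the vector fields $U/\Omega$, $X/\Omega$ and $V$. By \eqref{eq:coords}, the fields $\partial_s/\Omega$, $\partial_r/\Omega$ and $\partial_v$ are combinations of these three, with coefficients that are smooth in $(r,v)$ uniformly in $\Omega$. The Sobolev inequality on a box with sides of order $\Omega^{-1}$, $\Omega^{-1}$ and $1$ gives
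\begin{equation}\label{eq:sobolev}
\norm F_\infty\le C\Omega\,|F|_2 .
\end{equation}

Let $\Pi_+$ and $\Pi_-$ be the spectral projections of $\square$ on $(0,\infty)$ and $(-\infty,0)$.

\begin{lemma}\label{lem:casimir}
If $F$ is a finite linear combination of the $e_j$, then
\[
\big|\,|\square|^{\frac12}F\big|_m+|\Pi_-\square F|_m\le C_m\,\Omega\,|F|_{m+2}.
\]
\end{lemma}

\begin{proof}
Functions of $\square$ commute with $U,X,V$, so we may take $m=0$. We have $\norm{\square F}_2\le C\Omega^2|F|_2$ and $\norm{\,|\square|^{1/2}F}_2^2\le\norm F_2\norm{\square F}_2$, which bounds the first term.

Let $F_-=\Pi_-F$. Since $X$ is skew-symmetric, $\langle X^2F_-,|\square|F_-\rangle\le0$. Hence
\[
\norm{\square F_-}_2^2=\big\langle(X^2-X+UV)F_-,|\square|F_-\big\rangle\le\norm{(UV-X)F}_2\,\norm{\square F_-}_2 .
\]
Finally, $\norm{(UV-X)F}_2\le\Omega|F|_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:interpolation}}
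Fix $\beta\in\Cc_c^\infty((-1,1))$ equal to $1$ near $0$. In the coordinates \eqref{eq:coords} centred at $z_i$, define
\[
\chi_0=-\tfrac12\,\theta_i'(s)\,r^2\beta(\Omega r)\,\beta(k^3v),
\]
and let $\chi_0=0$ elsewhere. For large $k$, the $k$ pieces lie in disjoint embedded neighbourhoods of the arcs. By \eqref{eq:coords}, $\square\chi_0(h_sz_i)=\theta_i'(s)$ for $-1\le s\le2$.

The function $\chi_0$ is $O(\Omega^{-2})$, and its support has volume $O(\Omega^{-1})$. Each derivative along $U/\Omega$, $X/\Omega$ or $V$ costs a factor $O(k^3)$. Thus
\[
|\chi_0|_5\le C\Omega^{-\frac52}k^{15}=C\Omega^{-2}k^{-1},\qquad\norm{\chi_0}_{W^7}\le C\Omega^5 .
\]
Let $\Lambda=\Omega^8$, and let $\chi_1$ be the projection of $\chi_0$ on the eigenspaces of $\Delta$ with eigenvalue at most $\Lambda^2$. Then $\norm{\chi_0-\chi_1}_{W^6}\le C\Omega^{-3}$, so that
\begin{equation}\label{eq:chi1}
|\chi_1|_5\le C\Omega^{-2}k^{-1},\qquad\norm{\square\chi_0-\square\chi_1}_\infty\le C/k .
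\end{equation}
Set $\chi=\Pi_+\square\chi_1$. By \eqref{eq:sobolev}, Lemma~\ref{lem:casimir} and \eqref{eq:chi1}, we have $\norm{\Pi_-\square\chi_1}_\infty\le C\Omega^2|\chi_1|_4\le C/k$. Therefore
\begin{equation}\label{eq:onarc}
|\chi(h_sz_i)-\theta_i'(s)|\le C/k\qquad\text{for }-1\le s\le2 .
\end{equation}

For $\mu\ge\mu_1$, let $K_\mu$ be the solution of Ratner's equation
\[
K_\mu''+K_\mu'+\mu K_\mu=0,\qquad K_\mu(0)=0,\quad K_\mu'(0)=1 .
\]
The characteristic roots are $\frac12(-1\pm\sqrt{1-4\mu})$. By the choice of $\kappa$,
\begin{equation}\label{eq:K}
\sqrt\mu\,|K_\mu(t)|+|K'_\mu(t)|\le Ce^{-\kappa t}\qquad\text{for }t\ge0,
\end{equation}
uniformly in $\mu\ge\mu_1$. Using the functional calculus of $\square$ on the range of $\Pi_+$, define
\[
\gamma_t=K'_\square(t)\chi+K_\square(t)X\chi,\qquad\psi_t=K_\square(t)V\chi .
\]
Then $\gamma_0=\chi$. Since $X-X^2=\square+UV$, we have
\[
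\partial_t\gamma_t+\gamma_t-X\gamma_t=\big(K''_\square+K'_\square\big)\chi+K_\square\,(X-X^2)\chi=U\psi_t .
\]
This can be rewritten as $\partial_t(e^t\gamma_t\circ\phi_{-t})=U(\psi_t\circ\phi_{-t})$. We set $\gamma=\gamma_{\log T}$ and integrate:
\begin{equation}\label{eq:duhamel}
T\,\gamma\circ\phi_{-\log T}=\chi+U\Psi,\qquad\text{where}\quad\Psi=\int_0^{\log T}\psi_t\circ\phi_{-t}\diff t .
\end{equation}
The main point is that $\Psi$ is small. By \eqref{eq:sobolev}, \eqref{eq:K}, Lemma~\ref{lem:casimir} and \eqref{eq:chi1},
\[
\norm{\psi_t}_\infty\le C\Omega\,e^{-\kappa t}\,\big|\,|\square|^{\frac12}\chi_1\big|_3\le C\Omega^2e^{-\kappa t}|\chi_1|_5\le Ce^{-\kappa t}/k ,
\]
and so $\norm\Psi_\infty\le C/k$.

We now bound the frequencies. A joint eigenfunction with $\square=\mu$ and $\Theta=in$ has $\Delta=\mu+2n^2\ge n^2$. The fields $X$ and $V$ preserve $\mu$ and change $n$ by at most $1$. Hence $\chi$, $\gamma_t$ and $\psi_t$ lie in the sum of the eigenspaces of $\Delta$ with eigenvalue at most $(\Lambda+2)^2$. By Weyl's Law, this space has dimension at most $C\Lambda^3=Ck^{768}$. On it, $\norm\cdot_{\Cc^1}\le C\Lambda^3\norm\cdot_2$. Also $|\chi|_1\le C\Omega^2|\chi_1|_3\le C$. From \eqref{eq:K} we get
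\[
\norm\chi_{\Cc^1}\le Ck^{768},\qquad\norm{\gamma_t}_{\Cc^1}+\norm{\psi_t}_{\Cc^1}\le Ck^{800}e^{-\kappa t}.
\]
This proves the claims on $\gamma$. Since $X$ commutes with $\phi_t$, it also gives $\norm{X\Psi}_\infty\le Ck^{800}$.

Finally, for $z'=z_i\exp(rX)\exp(vV)$ with $|r|,|v|<\rho$, define
\[
E_i(h_sz')=\int_0^s\chi(h_{s'}z')\diff s'+\Psi(h_sz').
\]
The equation for $UE_i$ is \eqref{eq:duhamel}. We have $|\chi(h_{s}z')-\chi(h_sz_i)|\le C\rho k^{768}$, so \eqref{eq:onarc} gives $|E_i-\theta_i(s)|\le C/k$. Lastly, $|XE_i|\le C\norm\chi_{\Cc^1}+\norm{X\Psi}_\infty\le k^{1000}$. \qed

\section{Random phases and the invariance principle}\label{sec:random}

\subsection{A large deviation estimate}
Let $\PP$ have order $p$, and let
\[
k=k(T)=\big\lfloor(\log T)^{\min\{2,\,1/(2000p)\}}\big\rfloor .
\]
We fix the following data, on which constants may now depend:
\begin{itemize}
\item a set $\mathcal A=\{\alpha:\alpha\ge1/R,\ \norm\alpha_{\Cc^2}\le R\}$;
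\item a compact set $\mathcal L$ of tuples $\lambda=(\lambda_1,\dots,\lambda_d)$ of distinct positive numbers;
\item functions $f_1,\dots,f_d\in\Cc^1(M,\C)$, and complex step functions $u_1,\dots,u_d$ on $[0,1]$ whose jumps are at dyadic rationals;
\item a continuous function $\Upsilon$ on $M\times M$ with $|\Upsilon|\le1$.
\end{itemize}
For $\alpha\in\mathcal A$ and $\lambda\in\mathcal L$, the functions $\lambda_l\alpha$ are uniformly admissible and uniformly bounded. For an interval $I\subset[0,1]$ and \emph{any} $\alpha\in\Cc^2(M,\R)$, let
\[
\xi_l(I)=T^{-\frac12}S^{\lambda_l\alpha}_{f_l}(TI)(x),\qquad
Y(\alpha,x)=\Re\sum_l\int_0^1u_l\diff\xi_l .
\]
For $\alpha\in\mathcal A$, the expected limiting variance of $Y$ is $\Sigma=\frac12\sum_l\sigma^2(\lambda_l\alpha,f_l)\int_0^1|u_l|^2$. We measure the distance from the Gaussian law by
\[
\mathcal G_T(\alpha,\lambda)=\int_M\Upsilon\big(x,\phi_{\log T}(x)\big)\big(e^{iY(\alpha,x)}-e^{-\Sigma/2}\big)\diff\vol(x).
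\]

\begin{proposition}\label{prop:deviation}
For every $\varepsilon>0$, all sufficiently large $T$, and all $\lambda\in\mathcal L$,
\[
\PP\big\{\alpha\in\mathcal A:|\mathcal G_T(\alpha,\lambda)|>\varepsilon\big\}\le7\exp(-\varepsilon^2k/128).
\]
\end{proposition}

\begin{proof}
Let $I_1,\dots,I_{2^n}$ be the dyadic intervals of generation $n$ in $[0,1]$, where $n$ is so large that each $u_l$ has a constant value $u_{lj}$ on $I_j$. Let $I'_j$ be the concentric closed interval of length $(1-\eta)2^{-n}$. The parameters $n$ and $\eta$ will be chosen independently of $T$. We write $\xi(\alpha,x)$ and $\xi'(\alpha,x)$ for the arrays with entries $u_{lj}\xi_l(I_j)$ and $u_{lj}\xi_l(I'_j)$. Below, $o(1)$ refers to $T\to\infty$ with $n$ and $\eta$ fixed, and is uniform in $\alpha\in\mathcal A$ and $\lambda\in\mathcal L$.

\smallskip\noindent\emph{Step 1: independent phases.}
Let $\varpi$ be the convolution of the uniform distributions on the intervals $[0,2\pi/\omega]$, where $\omega$ runs over the non-zero numbers of the form $\lambda_l$ or $|\lambda_l\pm\lambda_{l'}|$. Its support is bounded uniformly on $\mathcal L$, and its Fourier transform vanishes at all these $\omega$. For an array $w=(w_{lj})$ and $r\in\R^{2^n}$, put
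\[
Z(w,r)=\exp\Big(i\,\Re\sum_{l,j}e^{i\lambda_lr_j}w_{lj}\Big),\qquad
Z_0(w)=\int Z(w,r)\diff\varpi^{\otimes2^n}(r).
\]
Both are $1$-Lipschitz in $w$ for the $\ell^1$ norm. Under $\varpi^{\otimes2^n}$, the variables $\Re\sum_le^{i\lambda_lr_j}w_{lj}$ are independent and centred, with variances $\frac12\sum_l|w_{lj}|^2$. Taylor's formula for their characteristic functions gives
\begin{equation}\label{eq:lindeberg}
|Z_0(w)-e^{-\Sigma/2}|\le\Big|\frac12\sum_{l,j}|w_{lj}|^2-\Sigma\Big|+C\sum_{l,j}|w_{lj}|^3 .
\end{equation}
The right-hand side depends only on the moduli $|w_{lj}|$. For $w=\xi(\alpha,x)$ with $\alpha\in\mathcal A$, its integral over $x$ is at most $C2^{-n/2}+o(1)$. This follows from Proposition~\ref{prop:fourth} and \eqref{eq:cocycle}, applied on each interval of a fixed dyadic partition on which the $u_l$ are constant.

\smallskip\noindent\emph{Step 2: sampling.}
For $1\le i\le k$, we choose independently
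\begin{itemize}
\item a point $z_i\sim\vol$;
\item an element $g_i\in G$, whose density is a rescaled smooth bump supported in the ball of radius $\rho^2$ around the identity;
\item a vector $r_i=(r_{ij})_j\sim\varpi^{\otimes2^n}$.
\end{itemize}
We denote the expectation over these choices by $\E$. Put $y_i=z_ig_i$ and $x_i=\phi_{-\log T}(y_i)$. The points $\mathbf x=(x_i)$ are independent with law $\vol$, and they are independent of $\mathbf r=(r_i)$.

A given pair of arcs comes within distance $k^{-2}$ with probability $O(k^{-4})$. Hence the $z_i$ are separated with probability $1-O(k^{-2})$. Fix smooth functions $\beta_j$, supported in the interior of $I_j$ and equal to $1$ near $I'_j$. If the $z_i$ are separated, let $\gamma$ be given by Proposition~\ref{prop:interpolation} for $\theta_i=\sum_jr_{ij}\beta_j$. Otherwise let $\gamma=0$. Thus $\gamma$ is a measurable function of $(z_i,r_i)_i$, and it does not depend on $\alpha$.

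\smallskip\noindent\emph{Step 3: subtracting $\gamma$ rotates the blocks.}
We claim that, for $\alpha\in\mathcal A$ and uniformly in $i,j,l$,
\begin{equation}\label{eq:rotate}
\E\Big[\mathbf 1_{\mathrm{separated}}\,\big|\xi'_{lj}(\alpha-\gamma,x_i)-e^{-i\lambda_lr_{ij}}\xi'_{lj}(\alpha,x_i)\big|\Big]=o(1).
\end{equation}
Condition on $\mathbf r$ and on a separated tuple $(z_i)$. For $0\le t\le T$, the point $\phi_{\log T}(h_tx_i)=h_{t/T}(y_i)$ lies in $\mathcal T_i$, with coordinates $(s,r,v)=(t/T,0,0)+O(\rho^2)$. By Proposition~\ref{prop:interpolation},
\[
\int_0^t\gamma\circ h_{t'}(x_i)\diff t'=E_i\big(\phi_{\log T}(h_tx_i)\big)-E_i(y_i),\qquad E_i(y_i)=O(1/k).
\]
Choose a cutoff $0\le\zeta\le1$ with $\norm\zeta_{\Cc^1}=O(1/\rho)$, supported in the part of $\mathcal T_i$ where $\beta_j(s)=1$. We require $\zeta(h_sy_i)=1$ for all $s\in I'_j$ and all possible values of $g_i$. Define
\[
m=\Big(\zeta\cdot\big(e^{-i\lambda_l(E_i-r_{ij})}-1\big)\Big)\circ\phi_{\log T}.
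\]
At the point $x_i$ we then have the exact identity
\[
S^{\lambda_l(\alpha-\gamma)}_{f_l}(TI'_j)=e^{i\lambda_lE_i(y_i)}\,e^{-i\lambda_lr_{ij}}\Big(S^{\lambda_l\alpha}_{f_l}(TI'_j)+S^{\lambda_l\alpha}_{f_lm}(TI'_j)\Big).
\]
On the support of $\zeta$ we have $\theta_i(s)=r_{ij}$. Composition with $\phi_{\log T}$ preserves the size of $X$-derivatives and divides that of $U$-derivatives by $T$. So Proposition~\ref{prop:interpolation} gives
\[
\norm m_\infty=O(1/k),\qquad\norm m_X\le k^C,\qquad\norm{Um}_\infty\le k^CT^{-\kappa}.
\]
The conditional density of $x_i$ is $w\circ\phi_{\log T}$, where $w$ is the conditional density of $y_i$. It satisfies $\norm w_{\Cc^1}\le k^C$, and the average of $w$ over $z_i$ is identically $1$. We apply Lemma~\ref{lem:multiplier}, remove the conditioning, and use Proposition~\ref{prop:second}. The result is
\[
T^{-1}\,\E\Big[\mathbf 1_{\mathrm{separated}}\,\big|S^{\lambda_l\alpha}_{f_lm}(TI'_j)(x_i)\big|^2\Big]=O\big(k^{-2}+k^CT^{-\kappa\delta/2}\big)=o(1).
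\]
Since $\xi'_{lj}(\alpha,\cdot)$ is bounded in $L^2$, the factor $e^{i\lambda_lE_i(y_i)}$ contributes $O(1/k)$. This proves \eqref{eq:rotate}.

\smallskip\noindent\emph{Step 4: an empirical average.}
For any $\alpha'\in\Cc^2(M,\R)$, define
\[
\mathcal S(\alpha',\mathbf x,\mathbf r)=\frac1k\sum_{i=1}^k\Upsilon(x_i,y_i)\Big(Z\big(\xi'(\alpha',x_i),r_i\big)-Z_0\big(\xi'(\alpha',x_i)\big)\Big).
\]
For fixed $\alpha'$ and $\mathbf x$, the summands are independent, centred and bounded by $2$. Hoeffding's inequality for the real and imaginary parts gives, for every $\alpha'$,
\begin{equation}\label{eq:hoeffding}
\E\,\mathbf 1\big\{|\mathcal S(\alpha',\mathbf x,\mathbf r)|>\varepsilon/2\big\}\le4\exp(-\varepsilon^2k/64).
\end{equation}

Now let $\alpha\in\mathcal A$, and consider $\mathcal S(\alpha-\gamma,\mathbf x,\mathbf r)$. Replace $\xi'(\alpha-\gamma,x_i)$ by the array
\[
\tilde\xi_i=\big(e^{-i\lambda_lr_{ij}}\xi_{lj}(\alpha,x_i)\big)_{l,j}.
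\]
By \eqref{eq:rotate}, and by Proposition~\ref{prop:second} on the sets $I_j\setminus I'_j$, the expected error is at most $C(2^n\eta)^{1/2}+o(1)$. We have $Z(\tilde\xi_i,r_i)=e^{iY(\alpha,x_i)}$, and \eqref{eq:lindeberg} lets us replace $Z_0(\tilde\xi_i)$ by $e^{-\Sigma/2}$. What remains is an average of $k$ independent variables, bounded by $2$, with mean $\mathcal G_T(\alpha,\lambda)$. Hence
\[
\E\,\big|\mathcal S(\alpha-\gamma,\mathbf x,\mathbf r)-\mathcal G_T(\alpha,\lambda)\big|\le C(2^n\eta)^{\frac12}+C2^{-n/2}+2k^{-\frac12}+o(1),
\]
with $C$ independent of $n$ and $\eta$. We choose $n$, then $\eta$, so that this is at most $\varepsilon/4$ for large $T$. By Markov's inequality, if $\alpha\in\mathcal A$ and $|\mathcal G_T(\alpha,\lambda)|>\varepsilon$, then
\begin{equation}\label{eq:half}
\E\,\mathbf 1\big\{|\mathcal S(\alpha-\gamma,\mathbf x,\mathbf r)|>\varepsilon/2\big\}\ge\tfrac12 .
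\end{equation}

\smallskip\noindent\emph{Step 5: quasi-invariance.}
Our choice of $k$ gives $k^{1000p}\le\sqrt{\log T}$. For large $T$, the Cameron--Martin norm of $\gamma$ therefore satisfies
\[
\norm\gamma_{\mathrm{CM}}=\Big(\sum_j\omega_j^{-2}\langle\gamma,e_j\rangle^2\Big)^{\frac12}\le Ce^{\sqrt{\log T}}\,k^{1000}\,T^{-\kappa}\le1 .
\]
The translate of $\PP$ by $-\gamma$ has a density whose $L^2(\PP)$ norm is $\exp(\frac12\norm\gamma^2_{\mathrm{CM}})$. So $\PP\{\alpha:\alpha-\gamma\in\mathcal E\}\le\sqrt{e\,\PP(\mathcal E)}$ for every Borel set $\mathcal E$. By \eqref{eq:half}, Fubini's Theorem, Jensen's inequality and \eqref{eq:hoeffding},
\begin{align*}
\PP\{\alpha\in\mathcal A:|\mathcal G_T(\alpha,\lambda)|>\varepsilon\}
&\le2\,\E\,\PP\{\alpha:|\mathcal S(\alpha-\gamma,\mathbf x,\mathbf r)|>\varepsilon/2\}\\
&\le2\sqrt e\,\Big(\E\,\PP\{\alpha':|\mathcal S(\alpha',\mathbf x,\mathbf r)|>\varepsilon/2\}\Big)^{\frac12}
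\le7e^{-\varepsilon^2k/128}.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $T_n=e^{\sqrt n}$. Then $k(T_n)$ grows like a power of $n$. By Proposition~\ref{prop:deviation} and the Borel--Cantelli Lemma, for each fixed $\lambda$ we have $\mathcal G_{T_n}(\alpha,\lambda)\to0$ for almost every $\alpha\in\mathcal A$.

If $p\le10^{-4}$, then $k(T_n)=n$. The bound then remains summable after a union over a $T_n^{-2}$-net of $\mathcal L$, which has $O(e^{2d\sqrt n})$ points. The variable $Y$ is $O(T^{3/2})$-Lipschitz in $\lambda$, and $\Sigma$ is continuous in $\lambda$. Hence, in this case, the convergence is almost surely uniform on $\mathcal L$.

We now let $\mathcal A$ and $\mathcal L$ run through countable exhausting families, and $f_l$, $u_l$, $\Upsilon$ through countable dense families. We discard the resulting null set of $\alpha$; when $p\le10^{-4}$, it is a Borel set defined without reference to $\PP$. By Proposition~\ref{prop:second}, the convergence extends to all $f_l$, $u_l$ and $\Upsilon$.

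The geodesic flow is mixing, so $(x,\phi_{\log T}(x))$ equidistributes in $M\times M$ when $x\sim\vol$. By L\'evy's Continuity Theorem, along $T_n$ the variables $x$, $\phi_{\log T}(x)$ and the dyadic increments of the processes $s\mapsto\xi_l([0,s])$ converge jointly. Their limits are, respectively, two points with law $\vol$ and the increments of $\sigma(\lambda_l\alpha,f_l)\mathcal B_l$, with the two points and the $\mathcal B_l$ independent.

Proposition~\ref{prop:fourth} gives $\norm{\xi_l([s,s'])}_4^4\le C|s-s'|^2$. By Kolmogorov's criterion the processes are tight, so they converge in $\Cc([0,1],\C^d)$. Since $T_{n+1}/T_n\to1$, tightness also gives convergence as $T\to\infty$ through all real values. Since the limit is independent of the component $x$, we may replace $\vol$ by a measure with continuous density, and then by any absolutely continuous measure.

Finally, we apply this convergence to the functions $\alpha f_l$ at scale $T/\bar\alpha$ and use \eqref{eq:transfer}. The points $\phi_{\log T}(x)$ and $\phi_{\log(T/\bar\alpha)}(x)$ differ by a fixed volume-preserving map, so \eqref{eq:main} follows. \qed

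\section{Individual orbits and ergodic sums}\label{sec:consequences}

\subsection{Proof of Corollary~\ref{cor:orbits}}
Compose the left-hand side of \eqref{eq:main} with a bounded Lipschitz function, and call the resulting function of $x$ by $F_T$. The derivative of $h_t$ is $O(1+t^2)$, so \eqref{eq:u} gives $\norm{F_T}_{\mathrm{Lip}}\le CT^4$. By \eqref{eq:equi} applied to $\alpha F_T$, the average of $F_T$ along any $h^\alpha$-orbit of length $T^A$ equals $\vol_\alpha(F_T)+O(T^{4-\kappa A})$. Taking $A=5/\kappa$ proves (i).

If (ii) failed, then $\sup_{T\ge1}T^{-1/2}|I_f(x,\lambda,T)|$ would be bounded on a set of positive volume. This contradicts Theorem~\ref{thm:main} for the normalised restriction of $\vol$ to that set. \qed

\subsection{Proof of Theorem~\ref{thm:maps}}
Let $\lambda_m=2\pi m/\tau$ and $f_2=U_\alpha^2f\in\Cc^1(M)$. We use the Euler--Maclaurin formula, with the second Bernoulli function expanded in its Fourier series. Uniformly in $x$ and $t$,
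\[
\sum_{0\le n\tau<t}f\circ h^\alpha_{n\tau}(x)-\frac1\tau\int_0^tf\circ h^\alpha_{t'}(x)\diff t'
=-\frac2\tau\,\Re\sum_{m\ge1}\lambda_m^{-2}\,I_{f_2}(x,\lambda_m,t)+O(1).
\]
The bounds \eqref{eq:maximal} and \eqref{eq:transfer} are uniform in $m$. Hence the supremum over $t\le N\tau$ of the terms with $m>m_0$ has $L^4$ norm $O(\sqrt N/m_0)$. Theorem~\ref{thm:main} applies to the terms with $m\le m_0$.

Two integrations by parts give $\lambda_m^{-2}\sigma_\alpha(f_2,\lambda_m)=\sigma_\alpha(f,\lambda_m)$, and $\sigma_\alpha(f_2,\lambda_m)$ is bounded in $m$. Thus $\varsigma$ is finite. Letting $m_0\to\infty$, the process in (i) converges, jointly with $\phi_{\log N}(x)$ and independently of it, to
\[
\frac2{\sqrt\tau}\sum_{m\ge1}\sigma_\alpha(f,\lambda_m)\,\Re\mathcal B_m .
\]
This is a real Brownian motion of variance $\varsigma^2$, which proves (i).

Under the hypothesis of (ii), the integrals of $F$ over horocycle arcs of length $L$ are $O(1+\sqrt L)$. By \eqref{eq:u} and the Flaminio--Forni expansion, uniformly in $x$,
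\[
\frac1{\tau\sqrt N}\int_0^{N\tau}f\circ h_t^\alpha(x)\diff t
=\frac1{\tau\sqrt N}\int_0^{u(x,N\tau)}F\circ h_t(x)\diff t
=\frac{\mathfrak D_TF(\phi_{\log T}(x))}{\sqrt{\tau\bar\alpha}}+o(1).
\]
The family $\{\mathfrak D_TF\}_T$ is precompact in $\Cc(M)$. Along any sequence on which it converges, (i) shows that the two distributions in (ii) have the same limit. This proves (ii). \qed

\end{document}
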